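\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mcg}{\mathrm{Mod}_g}
\newcommand{\Tg}{\mathcal{T}_g}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\qut}{\mathcal{Q}^1\mathcal{T}_g}
\newcommand{\qum}{\mathcal{Q}^1\mathcal{M}_g}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}(2)}
\newcommand{\SL}{\mathrm{SL}(2,\mathbf{R})}

\begin{document}

\title[Uniform spectral gaps for covers of moduli space]{Uniform spectral gaps for covers of moduli space:\\ Counting lattice points in congruence classes}
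\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a unitary representation of the monodromy group of an orbit closure of Abelian or quadratic differentials has a spectral gap if and only if the representation of $\SL$ it induces has one. It follows that the level $N$ covers of the moduli space of quadratic differentials have a spectral gap independent of $N$, and that the same holds for every orbit closure at squarefree levels. This extends a theorem of Magee on strata of Abelian differentials. We deduce a count of lattice points in Teichm\"uller space whose power saving error term is uniform over all congruence classes. We also show that a subgroup of the mapping class group has maximal critical exponent if and only if it is co-amenable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Selberg \cite{Sel65} showed that the first eigenvalue of the Laplacian on a congruence cover of the modular surface is at least $3/16$, whatever the level. Uniform gaps of this kind give lattice point counts that are uniform in the level, and such counts are what sieve methods require \cite{GN12,BGS11}. Brooks \cite{Bro86} and Burger \cite{Bur88} found the general principle behind them: a family of finite covers of a compact manifold has a uniform spectral gap exactly when the associated Schreier graphs are expanders.

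On moduli spaces of differentials the relevant operator is the Laplacian along Teichm\"uller discs. It has a spectral gap on every stratum \cite{AGY06,AR12} and on every $\SL$-orbit closure \cite{AG13}. Yoccoz proposed an analogue of Selberg's eigenvalue conjecture in this setting. Magee \cite{Mag19} proved a uniform gap for congruence covers of strata of Abelian differentials, at levels coprime to a fixed integer; see also \cite{Gut19,MR19}. His proof uses Rauzy--Veech induction, Dolgopyat estimates, and the representation theory of finite symplectic groups. To our knowledge, no uniform gap has been proved for general orbit closures, nor for the principal stratum of quadratic differentials, which is the one that governs the geometry of the mapping class group. In particular, the power saving version due to Arana-Herrera \cite{Ara20} of the lattice point count of Athreya, Bufetov, Eskin, and Mirzakhani \cite{ABEM12} applies to each finite index subgroup, but with no uniformity in the subgroup.

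The Brooks--Burger argument does not apply here, because the foliated Laplacian is not elliptic: a function of small energy could oscillate wildly across Teichm\"uller discs. In this paper we rule out such oscillation. This establishes the Brooks--Burger principle for every orbit closure and every unitary representation. We then run the counting method of \cite{Ara20} with coefficients in a representation.

\subsection*{Statements of the main theorems.} Fix a closed oriented surface $S_g$ of genus $g\geq2$, with mapping class group $\mcg$ and Teichm\"uller space $\Tg$. Set $h:=6g-6$ and $G:=\SL$. Let $\NN$ be a $G$-orbit closure in a stratum of unit area Abelian or quadratic differentials of genus $g$. Let $\tN$ be a connected component of the corresponding space of marked differentials. Its stabilizer $\Gamma_\NN\subseteq\mcg$ is the \emph{monodromy group} of $\NN$. The \emph{level $N$ cover} $\NN(N)$ is the quotient of $\tN$ by the kernel of the action of $\Gamma_\NN$ on $H_1(S_g;\ZZ/N)$.

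\begin{theorem}\label{theo:selberg}
For every orbit closure $\NN$ there exists $c=c(\NN)>0$ with the following property. For every squarefree $N$, the spectrum of the foliated Laplacian on $\SO$-invariant, mean zero functions in $L^2(\NN(N))$ is contained in $[c,\infty)$. If the image of $\Gamma_\NN$ in $\Sp(2g,\ZZ)$ has finite index, the same holds for every $N\geq1$.
\end{theorem}

The finite index hypothesis holds for the principal stratum of quadratic differentials, where $\Gamma_\NN=\mcg$. It also holds for every component of a stratum of Abelian differentials \cite{AMY18,Gut19}. By \cite{Rat87}, the Teichm\"uller geodesic flow on all of these covers mixes at a common exponential rate.

A unitary representation has a \emph{spectral gap} if it has no almost invariant vectors. A unitary representation $\rho$ of $\Gamma_\NN$ induces a representation $\Pi_\rho$ of $G$ on the square integrable $\rho$-equivariant functions on $\tN$. Theorem \ref{theo:selberg} is a consequence of the following transfer principle.

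\begin{theorem}\label{theo:transfer}
Let $\NN$ be an orbit closure and $\rho$ a unitary representation of $\Gamma_\NN$. Then $\Pi_\rho$ has a spectral gap if and only if $\rho$ does.
\end{theorem}

We turn to counting. Write $B_R(X)$ for the ball in the Teichm\"uller metric $d_{\mathcal T}$, and set
\[
\Gamma_R(X,Y):=\{\gamma\in\mcg \ | \ \gamma Y\in B_R(X)\}.
\]
By \cite{Ara20}, $\#\Gamma_R(X,Y)$ equals $C_g\, e^{hR}$ up to a power saving error, for a constant $C_g>0$.

\begin{theorem}\label{theo:congruence}
There exists $\kappa=\kappa(g)>0$ with the following property. Let $\KK\subseteq\Tg$ be compact. For all $X,Y\in\KK$, $R>0$, $N\geq1$, and $A\in\Sp(2g,\ZZ/N)$,
\[
\#\{\gamma\in\Gamma_R(X,Y) \ | \ \gamma \text{ acts on } H_1(S_g;\ZZ/N) \text{ by } A\}=\frac{C_g\, e^{hR}}{\#\Sp(2g,\ZZ/N)}+O_\KK\big(e^{(h-\kappa)R}\big).
\]
The implicit constant does not depend on $N$ or $A$.
\end{theorem}

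This is a case of a bound for arbitrary representations. Fix a finite generating set $\mathcal S$ of $\mcg$. We say that $\rho$ has \emph{gap at least $\epsilon$} if $\sum_{\gamma\in\mathcal S}|\rho(\gamma)v-v|^2\geq\epsilon^2|v|^2$ for all vectors $v$.

\begin{theorem}\label{theo:twisted}
For every $\epsilon>0$ there exists $\kappa=\kappa(g,\epsilon)>0$ with the following property. Let $\rho$ be a unitary representation of $\mcg$ with gap at least $\epsilon$, and let $\KK\subseteq\Tg$ be compact. For all $X,Y\in\KK$ and $R>0$,
\[
\bigg\|\sum_{\gamma\in\Gamma_R(X,Y)}\rho(\gamma)\bigg\|=O_{\KK,\epsilon}\big(e^{(h-\kappa)R}\big).
\]
\end{theorem}

Infinite dimensional representations give information on subgroups of infinite index. The \emph{critical exponent} of a subgroup $H\subseteq\mcg$ is
\[
\delta(H):=\limsup_{R\to\infty}\frac1R\log\#\big(H\cap\Gamma_R(X,X)\big)\leq h.
\]
It does not depend on $X$. The subgroup $H$ is \emph{co-amenable} if $\ell^2(\mcg/H)$ has almost invariant vectors. For normal $H$ this means that the quotient is amenable.

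\begin{theorem}\label{theo:amenable}
A subgroup $H\subseteq\mcg$ satisfies $\delta(H)=6g-6$ if and only if it is co-amenable.
\end{theorem}

Criteria of this type go back to Brooks \cite{Bro85}. Coulon, Dougall, Schapira, and Tapie \cite{CDST} proved one for strongly positively recurrent actions on Gromov hyperbolic spaces, a class that excludes Teichm\"uller space. For normal subgroups, the ``if'' direction of Theorem \ref{theo:amenable} follows from work of Coulon \cite{Cou24}. Another link between Teichm\"uller geometry and averaging on $\mcg$ was recently found by Eskin and Rafi \cite{ER26}, who realize the Thurston measure as a stationary measure. Our proofs do not use random walks.

\subsection*{Main ideas of the proofs.} The method of \cite{Ara20} writes the volume of a Teichm\"uller ball in polar coordinates and approximates the Jacobian by a product of two $\SO$-invariant functions. This turns a smoothed count into a matrix coefficient of $G$. We observe that the approximation holds in $\ell^1(\mcg)$, so each lattice point can be weighted by a unitary operator at no cost. Theorem \ref{theo:twisted} is thereby reduced to Theorem \ref{theo:transfer}.

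To prove Theorem \ref{theo:transfer} we follow a sequence of almost invariant vectors of $\Pi_\rho$ to the limit. There are three steps.
\begin{itemize}
\item The spectral gap of $\NN$ itself prevents the sequence from escaping to the cusp.
\item Mass escaping to high frequencies would define a finite $G$-invariant measure on the cosphere bundle of $\NN$. Forni's hyperbolicity theorem \cite{For02} shows that there is none.
\item The limit is therefore a nonzero invariant section of a flat bundle, and a Hopf argument shows that it is constant.
\end{itemize}
The measure in the second step is a microlocal defect measure in the sense of Tartar \cite{Tar90} and G\'erard \cite{Ger91}. The idea of turning almost invariant vectors into an invariant measure on a projective space is familiar from relative property (T) \cite{Bur91}. DeWitt and Dolgopyat \cite{DD25} use pseudodifferential operators in a related way to prove essential spectral gaps for random diffeomorphisms of closed manifolds.

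\subsection*{Scope of the results.} The proof of Theorem \ref{theo:transfer} is by compactness, so the constants $c$ and $\kappa$ above are not explicit. In particular, we obtain a qualitative analogue of Selberg's theorem and say nothing about the conjectural value $1/4$. The restriction to squarefree levels for general orbit closures comes only from the expansion theorem we quote.

\subsection*{Organization of the paper.} Background is collected in \S2. Assuming Theorem \ref{theo:transfer}, we prove Theorem \ref{theo:twisted} in \S3, and Theorems \ref{theo:selberg}, \ref{theo:congruence}, and \ref{theo:amenable} in \S4, which also contains a sieve application. In \S5 we draw two consequences of hyperbolicity. In \S6 we use them to prove Theorem \ref{theo:transfer}. The last two sections depend only on \S2.

\section{Preliminaries}

\subsection*{Outline of this section.} We describe the local structure of orbit closures, define the representations $\Pi_\rho$, and recall how spectral gaps control matrix coefficients.

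\subsection*{Orbit closures.} By \cite{EM18,EMM15}, an orbit closure $\NN$ is an immersed suborbifold cut out by real linear equations in period coordinates. It carries a finite, smooth, ergodic $G$-invariant measure. We replace $\NN$ by its normalization, which removes self-intersections. Then $\tN$ is a connected manifold with a smooth measure $\mu$. It has commuting, measure preserving actions of $G$ and of $\Gamma:=\Gamma_\NN$. The action of $\Gamma$ is properly discontinuous and has quotient $\NN$.

In period coordinates, a point $q\in\tN$ is a pair $(x,y)\in V\times V$ with $x\cup y=1$. Here $V$ is a real subspace of the cohomology relative to the zeroes, taken on the orientation double cover in the case of quadratic differentials, and $\cup$ is the intersection form. The group $G$ acts linearly on $V\times V=\RR^2\otimes V$. We write $a_t:=\mathrm{diag}(e^t,e^{-t})$, and $r_\theta$ for the rotation by $\theta$.

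The principal stratum of $\qut$, the space of marked unit area quadratic differentials, is connected and has full Masur--Veech measure. It is the case $\Gamma=\mcg$ of this setup.

\begin{theorem}[\cite{AG13}]\label{theo:AG}
The representation of $G$ on the space $L^2_0(\NN)$ of mean zero functions has a spectral gap.
\end{theorem}

\subsection*{Hyperbolicity.} There is a smooth splitting $T\tN=E^u\oplus\RR Z\oplus E^s$, invariant under $\Gamma$ and $a_t$, given by
\[
E^u:=\{(v,0) \ | \ v\cup y=0\},\qquad Z:=(x,-y),\qquad E^s:=\{(0,w) \ | \ x\cup w=0\}.
\]
The field $Z$ generates $a_t$. The generators $U:=(y,0)$ and $U':=(0,x)$ of the two horocycle flows lie in $E^u$ and $E^s$, respectively.

We measure tangent vectors with the norm of \cite{AGY06}. This is the supremum, over all saddle connections $\alpha$, of $|v(\alpha)+iw(\alpha)|/|x(\alpha)+iy(\alpha)|$. It is continuous and $\Gamma$-invariant.

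\begin{theorem}[{\cite{For02}, \cite[\S\S4--5]{AG13}}]\label{theo:hyp}
For all $q\in\tN$ and $t\geq0$, the operator norms of $Da_t|_{E^s(q)}$ and $Da_{-t}|_{E^u(q)}$ are at most $1$. For $\mu$-almost every $q$, both tend to $0$ as $t\to\infty$.
\end{theorem}

The first assertion is immediate from the definition of the norm. The second expresses the fact that the second Kontsevich--Zorich exponent is less than $1$.

\subsection*{Induced representations.} Representations act on separable Hilbert spaces. Choose a continuous function $\vartheta\geq0$ on $\tN$ such that the sum $\sum_{\gamma\in\Gamma}\vartheta(\gamma^{-1}q)$ is locally finite and equal to $1$. Then $\int\vartheta\,d\mu<\infty$. For a $\Gamma$-invariant function $F\geq0$, the integral $\int\vartheta F\,d\mu$ does not depend on $\vartheta$. Moreover, for each compact $C\subseteq\tN$,
\begin{equation}\label{eq:local}
\int_CF\,d\mu\preceq_C\int\vartheta F\,d\mu.
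\end{equation}

Let $\rho$ be a unitary representation of $\Gamma$ on $W$. Let $\mathcal H_\rho$ be the space of measurable functions $f\colon\tN\to W$ such that
\[
f(\gamma q)=\rho(\gamma)f(q)\quad\text{for all }\gamma\in\Gamma,\qquad\|f\|^2:=\int\vartheta\,|f|^2\,d\mu<\infty.
\]
The group $G$ acts unitarily on $\mathcal H_\rho$ by $\Pi_\rho(b)f:=f\circ b^{-1}$. The construction $\rho\mapsto\Pi_\rho$ commutes with direct sums. For a subgroup $H\subseteq\Gamma$ and $\rho=\ell^2(\Gamma/H)$, it yields $L^2(H\backslash\tN)$.

Given $w\in W$ and a bounded function $\eta$ whose support has relatively compact projection to $\Tg$, set
\[
f_{\eta,w}(q):=\sum_{\gamma\in\Gamma}\eta(\gamma^{-1}q)\,\rho(\gamma)w.
\]
Then $f_{\eta,w}\in\mathcal H_\rho$. Changing variables in each term gives the unfolding identity
\begin{equation}\label{eq:unfold}
\langle f,f_{\eta,w}\rangle=\int_{\tN}\overline{\eta(q)}\,\langle f(q),w\rangle\,d\mu(q),\qquad f\in\mathcal H_\rho.
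\end{equation}
The vectors $f_{\eta,w}$ with $\eta\in C^\infty_c(\tN)$ span a dense subspace, since by \eqref{eq:unfold} nothing nonzero is orthogonal to all of them.

\subsection*{Spherical functions.} Let $\Pi$ be a unitary representation of $G$. By the classification of the unitary dual, its $\SO$-fixed subspace has a spectral decomposition over parameters $s\in[0,1]\cup i\RR_{>0}$. The Laplacian acts by $(1-s^2)/4$, and the compression of $\Pi(a_t)$ acts by
\[
\varphi_s(t):=\frac1{2\pi}\int_0^{2\pi}|a_tr_\theta e_1|^{s-1}\,d\theta.
\]
Let $\sigma(\Pi)\in[0,1]$ be the largest real parameter in the spectrum, or $0$ if there is none. Then $\Pi$ has a spectral gap if and only if $\sigma(\Pi)<1$. For $t\geq0$ we have $|\varphi_s(t)|\leq\varphi_0(t)$ when $s$ is imaginary, and
\begin{equation}\label{eq:spherical}
e^{-(1-s)t}\leq\varphi_s(t)\preceq(1+t)\,e^{-(1-s)t}\qquad\text{for }0\leq s\leq1.
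\end{equation}
Hence all $\SO$-fixed vectors $f_1,f_2$ satisfy
\begin{equation}\label{eq:decay}
|\langle\Pi(a_{\pm t})f_2,f_1\rangle|\preceq(1+t)\,e^{-(1-\sigma(\Pi))t}\,\|f_1\|\,\|f_2\|.
\end{equation}

\subsection*{Constants.} The notations $A\preceq_*B$ and $A=O_*(B)$ involve constants that depend only on $g$ and on the parameters $*$.

\section{Effective twisted lattice point count in Teichm\"uller metric balls}

\subsection*{Outline of this section.} We prove Theorem \ref{theo:twisted}, assuming Theorem \ref{theo:transfer}. Throughout, $\tN$ is the principal stratum of $\qut$ and $\mu$ is the Masur--Veech measure.

\subsection*{Uniform decay of matrix coefficients.} Although Theorem \ref{theo:transfer} is qualitative, it applies to direct sums and so gives uniform bounds.

\begin{proposition}\label{prop:uniform}
For every $\epsilon>0$ there exists $\kappa_1=\kappa_1(g,\epsilon)\in(0,1)$ with the following property. If $\rho$ has gap at least $\epsilon$, and $f_1,f_2\in\mathcal H_\rho$ are $\SO$-fixed, then for all $t\geq0$,
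\[
|\langle f_2\circ a_t,f_1\rangle|\preceq_\epsilon e^{-\kappa_1t}\,\|f_1\|\,\|f_2\|.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:decay} it suffices to bound $\sigma(\Pi_\rho)$ away from $1$. Suppose that $\sigma(\Pi_{\rho_n})\to1$ and that every $\rho_n$ has gap at least $\epsilon$. Then $\rho:=\bigoplus_n\rho_n$ has gap at least $\epsilon$, while $\sigma(\Pi_\rho)=1$. This contradicts Theorem \ref{theo:transfer}.
\end{proof}

\subsection*{Polar coordinates.} Let $\pi\colon\qut\to\Tg$ be the projection and set $\m:=\pi_*\mu$. Write $d\mu=ds_X\,d\m(X)$, where $s_X$ is a probability measure on $S(X):=\pi^{-1}(X)$. Let $\widehat\mu$ and $\widehat\m$ be the induced measures on the moduli spaces $\qum$ and $\Mg$. They have the same total mass $\mathbf v$.

For fixed $X$, the map $(q,t)\mapsto\pi(a_tq)$ from $S(X)\times\RR_{>0}$ to $\Tg$ pulls $\m$ back to $\Delta(q,t)\,ds_X(q)\,dt$. The function $\Delta$ is $\mcg$-invariant. Write $\ell_{\min}(q)$ for the length of the shortest saddle connection of $q$. We use the following results of Arana-Herrera.

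\begin{theorem}[\cite{Ara20}]\label{theo:source}
There exist constants $\kappa_2\in(0,1)$ and $\Lambda_g>0$, a positive function $\lambda$ on the principal stratum that is invariant under $\mcg$ and $\SO$, and sets $\mathcal G_t\subseteq\qum$ with $\widehat\mu(\qum\setminus\mathcal G_t)\preceq e^{-\kappa_2t}$, with the following properties. Let $\KK\subseteq\Tg$ be compact, and let $\chi$ be the indicator function of $\mcg\cdot\KK$, viewed also as a function on $\qut$.
\begin{enumerate}
\item For $X,Y\in\KK$ we have $\#\Gamma_R(X,Y)=C_g\,e^{hR}+O_\KK(e^{(h-\kappa_2)R})$. Also, $\m(B_r(X))\succeq_\KK r^h$ for all $r$ below a threshold depending on $\KK$.
\item If $\chi(q)=1$, then $\lambda(q)\preceq_\KK\ell_{\min}(q)^{-(h-1)}$. For $X\in\KK$ and $\delta>0$,
\[
\int_{S(X)}\lambda\,ds_X=\Lambda_g,\qquad\int_{S(X)\cap\{\ell_{\min}<\delta\}}\lambda\,ds_X\preceq_\KK\delta.
\]
\item If $q$ lies in the principal stratum, projects into $\mathcal G_t$, and satisfies $\chi(q)=\chi(a_tq)=1$, then
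\[
\Delta(q,t)=\lambda(q)\,\lambda(a_tq)\,e^{ht}+O_\KK\Big(\big(\ell_{\min}(q)\,\ell_{\min}(a_tq)\big)^{-(h-1)}e^{(h-\kappa_2)t}\Big).
\]
\item For every $R>0$,
\[
\int_0^R\!\!\int_{\qum}\chi(q)\,\chi(a_tq)\,\Delta(q,t)\,d\widehat\mu\,dt=\frac{\Lambda_g^2}{h\mathbf v}\Big(\int\chi\,d\widehat\m\Big)^2e^{hR}+O_\KK\big(e^{(h-\kappa_2)R}\big).
\]
\end{enumerate}
\end{theorem}

In the numbering of \cite{Ara20}, (1) is Theorem 4.1 and Lemma 4.2, and (2) is contained in \S2 and Propositions 3.3--3.6. Part (3) and the bound for $\mathcal G_t$ are Theorems 3.7 and 3.10. Part (4) is Theorem 3.1, written in polar coordinates. After decreasing $\kappa_2$ we may assume that $\kappa_2<1-\sigma(L^2_0(\qum))$.

\subsection*{Approximating the Jacobian in total variation.} For $\KK$ and $\chi$ as above and $0<\delta<1$, define
\[
\psi:=\chi\cdot\lambda\cdot\mathbf 1_{\{\ell_{\min}\geq\delta\}},\qquad D(q,t):=\chi(q)\,\chi(a_tq)\,\Delta(q,t),\qquad D'(q,t):=\psi(q)\,\psi(a_tq)\,e^{ht}.
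\]
The function $\psi$ is invariant under $\mcg$ and $\SO$, and $\psi\preceq_\KK\delta^{-h}$.

\begin{lemma}\label{lem:TV}
For every $R>0$,
\[
\int_0^R\!\!\int_{\qum}|D-D'|\,d\widehat\mu\,dt\preceq_\KK\delta\,e^{hR}+\delta^{-2h}e^{(h-\kappa_2)R}.
\]
\end{lemma}

\begin{proof}
Write $|D-D'|=(D-D')+2(D'-D)_+$. By part (2) of Theorem \ref{theo:source},
\[
\int\psi\,d\widehat\mu=\Lambda_g\int\chi\,d\widehat\m+O_\KK(\delta).
\]
Applying \eqref{eq:decay} to the mean zero part of $\psi$ gives
\[
\int\psi\cdot(\psi\circ a_t)\,d\widehat\mu=\frac{\Lambda_g^2}{\mathbf v}\Big(\int\chi\,d\widehat\m\Big)^2+O_\KK\big(\delta+\delta^{-2h}e^{-\kappa_2t}\big).
\]
Multiply by $e^{ht}$, integrate over $[0,R]$, and compare with part (4). The main terms cancel, so the integral of $D-D'$ obeys the required bound.

The function $(D'-D)_+$ vanishes unless $\psi(q)\psi(a_tq)\neq0$. On $\mathcal G_t$ it is $O_\KK(\delta^{-2h}e^{(h-\kappa_2)t})$ by part (3). The complement of $\mathcal G_t$ has measure $O(e^{-\kappa_2t})$, and there $(D'-D)_+\leq D'\preceq_\KK\delta^{-2h}e^{ht}$. Integrating finishes the proof.
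\end{proof}

\subsection*{Proof of Theorem \ref{theo:twisted}.} We now weight each lattice point by $\rho$.

\begin{proof}[Proof of Theorem \ref{theo:twisted}]
We may assume $R\geq2$. Define $\chi$, $\psi$, $D$, and $D'$ using the closed $1$-neighborhood of $\KK$. Let $0<r\leq r_0$, where $r_0=r_0(\KK)\leq1/3$ is small enough for part (1) of Theorem \ref{theo:source}. Let $\phi_1$ and $\phi_2$ be the indicator functions of $B_r(X)$ and $B_r(Y)$, each divided by the measure of its ball. Then $\phi_i\preceq_\KK r^{-h}$. For $\gamma\in\mcg$ set
\[
P(\gamma):=\int_{\Tg}\int_{B_R(X')}\phi_1(X')\,\phi_2(\gamma^{-1}Y')\,d\m(Y')\,d\m(X')\in[0,1].
\]
By the triangle inequality, $P(\gamma)$ agrees with the indicator function of $\Gamma_R(X,Y)$ outside $\Gamma_{R+3r}(X,Y)\setminus\Gamma_{R-3r}(X,Y)$. Part (1) therefore gives
\begin{equation}\label{eq:step1}
\sum_\gamma\big|\mathbf 1_{\Gamma_R(X,Y)}(\gamma)-P(\gamma)\big|\preceq_\KK r\,e^{hR}+e^{(h-\kappa_2)R}.
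\end{equation}

In polar coordinates,
\[
P(\gamma)=\int_0^R\!\!\int_{\qut}\phi_1(\pi(q))\,\phi_2(\gamma^{-1}\pi(a_tq))\,D(q,t)\,d\mu\,dt.
\]
Let $P'(\gamma)$ be the same integral with $D'$ in place of $D$. By proper discontinuity, $\sum_\gamma\phi_i\circ\gamma^{-1}\preceq_\KK r^{-h}$ everywhere on $\Tg$. Folding the integral down to $\qum$ and using Lemma \ref{lem:TV}, we get
\begin{equation}\label{eq:step2}
\sum_\gamma|P(\gamma)-P'(\gamma)|\preceq_\KK r^{-2h}\big(\delta\,e^{hR}+\delta^{-2h}e^{(h-\kappa_2)R}\big).
\end{equation}

Let $w_1,w_2$ be unit vectors. Set $\eta_i:=(\phi_i\circ\pi)\cdot\psi$ and $f_i:=f_{\eta_i,w_i}$. These vectors are $\SO$-fixed and satisfy $\|f_i\|\preceq_\KK r^{-h}\delta^{-h}$. By \eqref{eq:unfold} and Proposition \ref{prop:uniform},
\begin{equation}\label{eq:step3}
\bigg|\sum_\gamma P'(\gamma)\,\langle\rho(\gamma)w_2,w_1\rangle\bigg|=\bigg|\int_0^Re^{ht}\,\langle f_2\circ a_t,f_1\rangle\,dt\bigg|\preceq_{\KK,\epsilon}r^{-2h}\delta^{-2h}e^{(h-\kappa_1)R}.
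\end{equation}

Let $\kappa_3:=\min\{\kappa_1,\kappa_2\}$ and take $\delta:=r^{2h+1}$. Every $\rho(\gamma)$ has norm one, so \eqref{eq:step1}, \eqref{eq:step2}, and \eqref{eq:step3} give
\[
\bigg\|\sum_{\gamma\in\Gamma_R(X,Y)}\rho(\gamma)\bigg\|\preceq_{\KK,\epsilon}r\,e^{hR}+r^{-4h(h+1)}e^{(h-\kappa_3)R}.
\]
The theorem follows with $\kappa:=\kappa_3/(2h+1)^2$ and $r:=r_0e^{-\kappa R}$.
\end{proof}

\section{Congruence covers and growth of subgroups}

\subsection*{Outline of this section.} We deduce Theorems \ref{theo:selberg}, \ref{theo:congruence}, and \ref{theo:amenable} from Theorems \ref{theo:transfer} and \ref{theo:twisted}. We also give an application that needs uniformity in the level.

\subsection*{Uniform spectral gaps.} Recall that for $g\geq2$ the group $\Sp(2g,\ZZ)$ and its finite index subgroups have property (T) \cite{BHV08}. For other monodromy groups we use a theorem of Salehi Golsefidy and Varj\'u \cite{SGV12}. It states that if the Zariski closure of a finitely generated group $L\subseteq\mathrm{GL}(n,\ZZ)$ has perfect identity component, then the Cayley graphs of the reductions of $L$ modulo squarefree integers form a family of expanders.

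\begin{proof}[Proof of Theorem \ref{theo:selberg}]
Let $L$ be the image of $\Gamma_\NN$ in $\Sp(2g,\ZZ)$, and $L_N$ its reduction modulo $N$. Let $\rho_N$ be the representation of $\Gamma_\NN$ on mean zero functions on $L_N$. Then
\[
L^2_0(\NN(N))=L^2_0(\NN)\oplus\mathcal H_{\rho_N}.
\]
By Theorems \ref{theo:AG} and \ref{theo:transfer}, it suffices to show that $\bigoplus_N\rho_N$ has a spectral gap, where $N$ runs over the levels in question.

This representation has no nonzero invariant vector. If $L$ has finite index in $\Sp(2g,\ZZ)$, we conclude by property (T). In general, the cone over $\NN$ is algebraic by Filip \cite{Fil16}. Its level $3$ cover is a smooth quasi-projective variety carrying a family of curves, and the monodromy of this family has finite index in $L$. Hence $L$ is finitely generated. By Deligne \cite[Corollaire 4.2.9]{Del71}, its Zariski closure has semisimple, and so perfect, identity component. The theorem of \cite{SGV12} now gives the spectral gap for the sum over squarefree $N$.
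\end{proof}

\subsection*{Counting in congruence classes.} The group $\mcg$ surjects onto $\Sp(2g,\ZZ)$ and onto each finite group $L_N:=\Sp(2g,\ZZ/N)$.

\begin{proof}[Proof of Theorem \ref{theo:congruence}]
By property (T) there exists $\epsilon=\epsilon(g)>0$ such that every $\rho_N$ has gap at least $\epsilon$. For $A\in L_N$ let $w_A:=\mathbf 1_{\{A\}}-1/\#L_N$, a vector of norm at most one in $\ell^2(L_N)$. If $\gamma$ reduces to $A'$, then
\[
\langle\rho_N(\gamma)w_I,w_A\rangle=\mathbf 1_{\{A'=A\}}-1/\#L_N.
\]
Sum over $\Gamma_R(X,Y)$, and apply Theorem \ref{theo:twisted} and part (1) of Theorem \ref{theo:source}.
\end{proof}

The following consequence is an analogue for Teichm\"uller balls of results of Rivin \cite{Riv08} and Kowalski \cite{Kow08} for random walks. The sieve argument is a standard one.

\begin{corollary}
There exists $\kappa_4=\kappa_4(g)>0$ such that, for $X,Y\in\KK$, the number of $\gamma\in\Gamma_R(X,Y)$ whose characteristic polynomial on $H_1(S_g;\ZZ)$ is reducible is $O_\KK(e^{(h-\kappa_4)R})$.
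\end{corollary}

\begin{proof}
For a prime $p$, let $\Omega_p\subseteq L_p$ be the set of matrices with irreducible characteristic polynomial, and let $\omega_p$ be its density. There exist $p_0$ and $c_0>0$ such that $\omega_p\geq c_0$ for $p>p_0$ \cite{Cha97,Kow08}. Let $n$ be the number of primes in $(p_0,Q]$, and define
\[
\Sigma(\gamma):=\sum_{p_0<p\leq Q}\big(\mathbf 1_{\Omega_p}(\gamma)-\omega_p\big).
\]
For $p\neq p'$ we have $L_{pp'}=L_p\times L_{p'}$, a group of order at most $Q^{8g^2}$. On it, the product of the corresponding two summands has mean zero. Theorem \ref{theo:congruence} gives
\[
\sum_{\gamma\in\Gamma_R(X,Y)}\Sigma(\gamma)^2\preceq_\KK n\,e^{hR}+n^2Q^{8g^2}e^{(h-\kappa)R}.
\]
If the polynomial of $\gamma$ is reducible, then $|\Sigma(\gamma)|\geq c_0n$. So the number of such $\gamma$ is $O_\KK(e^{hR}/n+Q^{8g^2}e^{(h-\kappa)R})$. Take $Q:=e^{\kappa R/(16g^2)}$.
\end{proof}

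\subsection*{The amenability criterion.} Let $\nu$ be the Thurston measure on measured foliations. It is $\mcg$-invariant and homogeneous of degree $h$. Write $\Re(q)$ and $\Im(q)$ for the two measured foliations of $q$. Up to a constant factor, the Masur--Veech measure of a set $A\subseteq\qut$ is the $\nu\times\nu$ measure of the cone
\[
\{(u\,\Re(q),u\,\Im(q)) \ | \ q\in A,\ 0<u\leq1\};
\]
see \cite[\S2]{Ara20}.

\begin{proof}[Proof of Theorem \ref{theo:amenable}]
Let $\rho$ be the representation on $\ell^2(\mcg/H)$, and let $w$ be the indicator function of the trivial coset. Then $\langle\rho(\gamma)w,w\rangle=\mathbf 1_H(\gamma)$. If $H$ is not co-amenable, then $\rho$ has gap at least $\epsilon$ for some $\epsilon>0$, and Theorem \ref{theo:twisted} gives $\delta(H)<h$.

Conversely, suppose $\delta(H)<h$, and fix $0<\kappa<\min\{1,h-\delta(H)\}$. Let $\eta$ be a bounded, $\SO$-invariant function with compact support in $\qut$, and set $f:=f_{\eta,w}$. Under the identification $\mathcal H_\rho=L^2(H\backslash\qut)$, such vectors $f$ are dense among the $\SO$-fixed vectors. By \eqref{eq:unfold},
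\[
\langle f\circ a_t,f\rangle=\sum_{\gamma\in H}\int\overline{\eta(q)}\,\eta(\gamma^{-1}a_tq)\,d\mu(q).
\]
A term vanishes unless $d_{\mathcal T}(X,\gamma X)\leq t+O_{\eta,X}(1)$. Choose a bounded, star-shaped set $B$ of measured foliations that contains $\Re(q)$ and $\Im(q)$ for all $q$ in the support of $\eta$. Where the integrand is nonzero, $\Re(q)\in e^{-t}\gamma B$ and $\Im(q)\in B$. So each term is $O_\eta(e^{-ht}\nu(B)^2)$, and therefore $\langle f\circ a_t,f\rangle=O_{\eta,H,\kappa}(e^{-\kappa t})$.

Imaginary parameters contribute $O((1+t)e^{-t})$ to this matrix coefficient. By the lower bound in \eqref{eq:spherical}, the spectral measure of $f$ therefore gives no mass to $(1-\kappa,1]$. By density, $\sigma(\Pi_\rho)\leq1-\kappa$. Theorem \ref{theo:transfer} shows that $\rho$ has a spectral gap, so $H$ is not co-amenable.
\end{proof}

\section{Invariant measures and invariant sections}

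\subsection*{Outline of this section.} From now on $\NN$ is an arbitrary orbit closure and $\Gamma=\Gamma_\NN$. We use Theorem \ref{theo:hyp} to exclude invariant measures on the cosphere bundle and to classify invariant vectors of induced representations.

\subsection*{Measures on the cosphere bundle.} Let $S^*\tN$ be the bundle of nonzero covectors modulo positive scaling. A diffeomorphism $b$ of $\tN$ acts on covectors by $b\cdot\xi:=\xi\circ Db^{-1}$.

\begin{proposition}\label{prop:nomeasure}
Let $\mathfrak m$ be a Radon measure on $S^*\tN$ that is invariant under $G$ and $\Gamma$, and whose projection to $\tN$ is at most $\mu$. Then $\mathfrak m=0$.
\end{proposition}

\begin{proof}
For a covector $\xi$ at $q$, let $n_s(\xi)$ and $n_u(\xi)$ be the norms of its restrictions to $E^s$ and $E^u$, and let $n_0(\xi):=|\xi(Z)|$. For $t\geq0$, invariance of the splitting and Theorem \ref{theo:hyp} give
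\[
n_0(a_t\xi)=n_0(\xi),\qquad n_u(a_t\xi)\leq n_u(\xi),\qquad n_s(a_t\xi)\geq n_s(\xi)\,\big\|Da_t|_{E^s(q)}\big\|^{-1}.
\]
The ratio $n_s/(n_0+n_u)$ is a $\Gamma$-invariant function on $S^*\tN$ with values in $[0,\infty]$. The projection of $\mathfrak m$ is absolutely continuous. So, for $\mathfrak m$-almost every $\xi$ at which the ratio is positive, it tends to infinity along the forward orbit of $\xi$.

The measure $\mathfrak m$ descends to a finite $a_t$-invariant measure on $\Gamma\backslash S^*\tN$. By Poincar\'e recurrence, the ratio equals $0$ or $\infty$ almost everywhere. Reversing time gives the same conclusion for $n_u/(n_0+n_s)$. Thus $\mathfrak m$ is supported on the closed set $\mathcal Z$ of covectors for which only one of $n_s$, $n_0$, $n_u$ is nonzero.

Suppose $\xi$ lies in the support of $\mathfrak m$. The support is $G$-invariant, so $r_\theta\xi\in\mathcal Z$ for all $\theta$. Restriction to the directions of $G$-orbits is an equivariant map from covectors to $\mathfrak{sl}(2,\RR)^*$ with its coadjoint action. It sends $\mathcal Z$ into the union of the three coordinate axes dual to $Z$, $U$, and $U'$. A nonzero $\SO$-orbit contained in this union is connected, so it spans an invariant axis. But the only $\SO$-invariant line is the annihilator of $Z$ and $U+U'$, which is not an axis. Hence every $r_\theta\xi$ vanishes on $Z$, $U$, and $U'$.

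Extend $\xi$ to a linear functional $(\xi_1,\xi_2)$ on $V\times V$ by declaring it to be zero on the radial vector $(x,y)$. It then vanishes on $(x,0)$, $(y,0)$, $(0,x)$, and $(0,y)$. Since $V=\RR x\oplus\{v \ | \ v\cup y=0\}$, we have $n_u(\xi)=0$ if and only if $\xi_1=0$. Similarly, $n_s(\xi)=0$ if and only if $\xi_2=0$. As $\xi\in\mathcal Z$, exactly one of $\xi_1$ and $\xi_2$ vanishes.

The same reasoning applies to $r_\theta\xi$. For small $\theta$ it is given, in the same chart, by
\[
(\cos\theta\,\xi_1-\sin\theta\,\xi_2,\ \sin\theta\,\xi_1+\cos\theta\,\xi_2).
\]
For small $\theta\neq0$ neither component vanishes, which is a contradiction. So the support of $\mathfrak m$ is empty.
\end{proof}

\subsection*{A Hopf argument.} The following statement holds for representations of any dimension.

\begin{proposition}\label{prop:hopf}
Let $\rho$ be a unitary representation of $\Gamma$, and let $f\in\mathcal H_\rho$ be fixed by every $a_t$. Then $f$ is almost everywhere equal to a constant, which is a $\rho$-invariant vector.
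\end{proposition}

\begin{proof}
We show that $\int f\operatorname{div}(\mathbf y)\,d\mu=0$ for every smooth, compactly supported vector field $\mathbf y$ on $\tN$, where the divergence is taken with respect to $\mu$. Since $\tN$ is connected, this implies that $f$ is constant. Equivariance then shows that the constant is invariant.

The splitting of $T\tN$ is smooth, so we may treat its three summands separately. If $\mathbf y=\phi Z$ for a function $\phi$, then $\operatorname{div}(\mathbf y)=Z\phi$, and the claim follows from the invariance of $f$.

Suppose $\mathbf y$ is tangent to $E^s$. Given $\epsilon>0$, choose a smooth $f'\in\mathcal H_\rho$, compactly supported modulo $\Gamma$, with $\|f-f'\|\leq\epsilon$. The norm of $Df'$ is $\Gamma$-invariant, hence bounded. Using $f=f\circ a_t$ and integrating by parts,
\[
\int f\operatorname{div}(\mathbf y)\,d\mu=\int\big((f-f')\circ a_t\big)\operatorname{div}(\mathbf y)\,d\mu-\int Df'(Da_t\,\mathbf y)\,d\mu.
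\]
By \eqref{eq:local} and the unitarity of $\Pi_\rho$, the first term is $O_{\mathbf y}(\epsilon)$, uniformly in $t$. The second has norm at most $\sup\|Df'\|\cdot\int\|Da_t\,\mathbf y\|\,d\mu$. This tends to $0$ as $t\to\infty$, by Theorem \ref{theo:hyp} and dominated convergence. Letting $\epsilon\to0$ proves the claim. For $E^u$, let $t\to-\infty$ instead.
\end{proof}

\section{The transfer principle}

\subsection*{Outline of this section.} We prove Theorem \ref{theo:transfer}. Starting from almost invariant vectors of $\Pi_\rho$, we construct a weak limit and a measure that records what is lost in the limit. We then apply the results of \S5.

\subsection*{No escape to the cusp.} Let $\rho$ act on $W$, and suppose $\Pi_\rho$ has no spectral gap. Choose $f_n\in\mathcal H_\rho$ with $\|f_n\|^2=\int\vartheta\,d\mu$ such that $\|f_n\circ b-f_n\|\to0$, uniformly for $b$ in compact subsets of $G$.

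The norms $|f_n|$ are functions on $\NN$. They are almost invariant, because
\[
\big||f_n|\circ b-|f_n|\big|\leq|f_n\circ b-f_n|.
\]
By Theorem \ref{theo:AG} their mean zero parts tend to $0$, so $|f_n|\to1$ in $L^2(\NN)$. By \eqref{eq:local}, for every $b\in G$,
\begin{equation}\label{eq:almost}
|f_n|\to1\quad\text{and}\quad f_n\circ b-f_n\to0\qquad\text{in }L^2_{\mathrm{loc}}(\tN).
\end{equation}

\subsection*{The weak limit.} Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers, and write $\lim_{\mathcal U}$ for limits along it. Let $W_{\mathcal U}$ be the Hilbert space ultrapower of $W$, with its representation $\rho_{\mathcal U}$. For a compactly supported $\phi\in L^2(\tN)$, let $T(\phi)\in W_{\mathcal U}$ be the class of the bounded sequence $\int\phi f_n\,d\mu$.

Let $C\subseteq\tN$ be compact and let $(e_j)$ be an orthonormal basis of $L^2(C)$. Bessel's inequality, applied to finite partial sums, and \eqref{eq:almost} give
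\[
\sum_j|T(e_j)|^2\leq\lim_{\mathcal U}\int_C|f_n|^2\,d\mu=\mu(C).
\]
Hence there is a unique $f\in L^2_{\mathrm{loc}}(\tN;W_{\mathcal U})$ such that $T(\phi)=\int\phi f\,d\mu$ for all $\phi$. On $C$ it equals $\sum_j\overline{e_j}\,T(e_j)$. Since $\int_C|f|^2\,d\mu\leq\mu(C)$ for all $C$, we have $|f|\leq1$ almost everywhere.

The function $f$ takes values in the closure of the image of $T$, which is a separable $\rho_{\mathcal U}$-invariant subspace. By uniqueness, $f$ is $\rho_{\mathcal U}$-equivariant. By uniqueness and \eqref{eq:almost}, $f\circ b=f$ for every $b\in G$.

\subsection*{The defect measure.} Let $\mathcal A$ be the $*$-algebra of classical pseudodifferential operators of order $0$ on $\tN$ with compactly supported Schwartz kernels. We use the following standard facts \cite[\S18.1]{Hor85}.
\begin{itemize}
\item The elements of $\mathcal A$ are bounded on $L^2(\tN,\mu)$.
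\item The principal symbol is a surjective $*$-homomorphism $\mathcal A\to C_c^\infty(S^*\tN)$, and its kernel consists of compact operators.
\item Conjugation by a diffeomorphism preserves $\mathcal A$ and acts on symbols through the induced map of $S^*\tN$.
\end{itemize}
A bounded operator $A$ on scalar functions acts on Hilbert space valued functions as $A\otimes1$, with the same norm.

\begin{proposition}\label{prop:defect}
There is a Radon measure $\mathfrak m$ on $S^*\tN$, invariant under $G$ and $\Gamma$, whose projection to $\tN$ is $(1-|f|^2)\,\mu$.
\end{proposition}

\begin{proof}
Consider bounded operators $A$ on $L^2(\tN,\mu)$ such that $A=\mathbf 1_CA\mathbf 1_C$ for some compact set $C$. These include the elements of $\mathcal A$. For such $A$, define
\[
\mathcal L(A):=\lim_{\mathcal U}\int\langle Af_n,f_n\rangle\,d\mu-\int\langle Af,f\rangle\,d\mu.
\]
Then $|\mathcal L(A)|\leq2\mu(C)\|A\|$.

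If $A$ has rank one, say $A\phi=\phi_1\int\phi_2\phi\,d\mu$, then both terms equal $\langle T(\phi_2),T(\overline{\phi_1})\rangle$. So $\mathcal L$ vanishes on operators of finite rank and, by continuity, on compact operators. Its restriction to $\mathcal A$ therefore depends only on the principal symbol. We regard it as a linear functional on $C_c^\infty(S^*\tN)$.

This functional is positive. Let $B\in\mathcal A$ have kernel supported in $C\times C$, and let $(e_j)$ be an orthonormal basis of $L^2(C)$. By the definition of $f$, the vector $\int e_j\,Bf\,d\mu$ is the class of the sequence $\int e_j\,Bf_n\,d\mu$. Bessel's inequality gives
\[
\int|Bf|^2\,d\mu\leq\lim_{\mathcal U}\int|Bf_n|^2\,d\mu,
\]
that is, $\mathcal L(B^*B)\geq0$. Now let $\mathfrak a\geq0$ be a symbol, and choose a real function $\phi\in C^\infty_c(\tN)$ equal to $1$ on the projection of its support. For every $\epsilon>0$, the function $\mathfrak a+\epsilon\phi^2$ is the square of the smooth symbol $\phi\sqrt{\mathfrak a+\epsilon}$. Hence $\mathcal L(\mathfrak a)\geq-\epsilon\mathcal L(\phi^2)$, and so $\mathcal L(\mathfrak a)\geq0$. It follows that $\mathcal L$ is integration against a Radon measure $\mathfrak m$.

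Taking $A$ to be multiplication by a function in $C_c^\infty(\tN)$ and using \eqref{eq:almost} identifies the projection of $\mathfrak m$.

It remains to check invariance. Conjugating $A$ by $b\in G$ amounts to replacing $f_n$ and $f$ by $f_n\circ b^{\pm1}$ and $f\circ b^{\pm1}$. This does not change $\mathcal L(A)$, by \eqref{eq:almost} and the invariance of $f$. Conjugating $A$ by $\gamma\in\Gamma$ amounts to multiplying $f_n$ and $f$ by the constant unitary operators $\rho(\gamma)^{\pm1}$ and $\rho_{\mathcal U}(\gamma)^{\pm1}$. These commute with $A\otimes1$, so again $\mathcal L(A)$ is unchanged.
\end{proof}

\subsection*{Proof of Theorem \ref{theo:transfer}.} We show that each of $\rho$ and $\Pi_\rho$ has almost invariant vectors if the other does.

\begin{proof}[Proof of Theorem \ref{theo:transfer}]
Suppose $\Pi_\rho$ has no spectral gap, and construct $f$ and $\mathfrak m$ as above. By Proposition \ref{prop:nomeasure} we have $\mathfrak m=0$, so $|f|=1$ almost everywhere. By Proposition \ref{prop:hopf}, $f$ is equal to a $\rho_{\mathcal U}$-invariant unit vector. Represent it by a sequence $w_n\in W$. Then $\lim_{\mathcal U}|w_n|=1$, and $\lim_{\mathcal U}|\rho(\gamma)w_n-w_n|=0$ for every $\gamma\in\Gamma$. Thus $\rho$ has almost invariant vectors.

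Conversely, let $w_n$ be unit vectors with $|\rho(\gamma)w_n-w_n|\to0$ for every $\gamma\in\Gamma$. Define
\[
f_n(q):=\sum_{\gamma\in\Gamma}\vartheta(\gamma^{-1}q)\,\rho(\gamma)w_n.
\]
These functions are equivariant and satisfy $|f_n|\leq1$. The sum is locally finite, so $f_n-w_n\to0$ uniformly on compact subsets of $\tN$. Since $\vartheta$ is integrable, $\|f_n\|^2\to\int\vartheta\,d\mu$, and $\|f_n\circ b-f_n\|\to0$ uniformly for $b$ in compact subsets of $G$. Thus $\Pi_\rho$ has almost invariant vectors.
\end{proof}

\end{document}
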